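# Power savings for translates of maximal torus orbits and for integral matrices with a given characteristic polynomial

Claude

*Autonomous unpublished manuscript*

## 1. Results

### Setting

Let $M$ be a number field of degree $m$ with ring of integers $\mathcal O$, and let $N\ge2$. Put $\mathbb K=M\otimes\mathbb R$, $V=\mathbb K^N$, $G=\mathrm{SL}_N(\mathbb K)$ and $D=mN(N-1)/2$. Let $\Gamma\subset \mathrm{SL}_N(M)$ be commensurable with $\mathrm{SL}_N(\mathcal O)$, and let $\mu_X$ be the invariant probability measure on $X=G/\Gamma$. Fix a $\Gamma$-invariant lattice $\Lambda\subset M^N$ and put
$$\operatorname{ht}(g\Gamma)=\max\Big(1,\max_{0\ne v\in\Lambda}\|gv\|^{-1}\Big).$$
Lipschitz and $C^l$ norms on $X$ include the supremum norm and refer to a right-invariant metric on $G$.

Let $A_0\in M_N(M)$ have squarefree characteristic polynomial $p=p_1\cdots p_r$, with $p_i$ irreducible over $M$ of degree $N_i$. Let $T$ be its centralizer in $G$, with Lie algebra $\mathfrak t$. Every maximal $\mathbb Q$-torus arises in this way, and its $\mathbb Q$-rank is $r-1$.

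Put $V_i=\ker p_i(A_0)$, and represent this real subspace by $\mathbf v_i\in\bigwedge^{mN_i}\Lambda$. For $I\subset\{1,\dots,r\}$ put
$$V_I=\bigoplus_{i\in I}V_i,\quad N_I=\sum_{i\in I}N_i,\quad \mathbf v_I=\bigwedge_{i\in I}\mathbf v_i,\quad H_I(g)=\|g\mathbf v_I\|,\quad s_I=\tfrac12N_I(N-N_I).$$
Call $I$ *proper* if $0<N_I<N$. Let $\mathfrak a=\{\xi\in\mathbb R^r:\sum N_i\xi_i=0\}$, with $\xi$ acting on $V_i$ as the scalar $\xi_i$, and write $\xi(I)=\sum_{i\in I}N_i\xi_i$.

We have $T=e^{\mathfrak a}\times T^1$, where $T^1$ fixes each $\mathbf v_i$ up to sign, and $\Gamma_T=\Gamma\cap T$ is cocompact in $T^1$. Let $\mu_T=d\xi\,dt$ be the invariant measure on $T\Gamma/\Gamma$, with $T^1/\Gamma_T$ of mass one. Define the polytopes
$$\Omega_g=\{\xi: H_I(ge^\xi)\ge1\text{ for all proper }I\},\qquad \Pi=\{\xi:\xi(I)\ge-s_I\text{ for all }I\}.$$
When $r=1$, both are points of volume one.

Any $\mathbb K$-basis $\mathbf e_1,\dots,\mathbf e_N$ of $V$, rational or not, determines a regular nilpotent element and a diagonal flow:
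$$\mathsf e=\sum_iE_{i,i+1},\qquad a_R=\operatorname{diag}\big(R^{(N-1)/2},R^{(N-3)/2},\dots,R^{-(N-1)/2}\big).$$
A *cyclic basis* is one of the form $\mathbf e_i=A_0^{N-i}v$.

### Previous results

Zhang [Z1], extending Eskin–Mozes–Shah [EMS] and Shapira–Zheng [SZ], classified the limits of $g\mu_T$ up to scalars. He deduced that the number of integral matrices with characteristic polynomial $p$ and norm at most $R$ is asymptotic to $c_pR^D(\log R)^{r-1}$. The classification was extended to observable subgroups in [Z2]. Luo–Song–Zeng [LSZ] extended the count to polynomials with repeated factors. None of these results has a rate.

To my knowledge, rates were known only for $N\le3$.

* For $N=2$, see [DRS, BO] in the anisotropic case and [OS] in the split case. Kelmer–Kontorovich [KK] found the second term and a power saving in the split case, and Zhang [Z3] treated number fields.
* For $N=3$, Sarkar [Sa] proved a power saving for translates of compact torus orbits in regular directions. He also proved one for the count, when $M=\mathbb Q$ and $p$ is irreducible and totally real. He uses the effective Ratner theorem of [LMWY].

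### New results

We obtain power savings for every $N$, every number field and every maximal $\mathbb Q$-torus, including all lower-order terms. Throughout, $\kappa,c,C>0$, $l\in\mathbb N$ and implied constants depend only on the fixed data, and may change from line to line.

**Theorem A (translates).**

(a) *Fix a basis. Let $S$ be large, and suppose that $\operatorname{Ad}(g)\mathfrak t$ contains a matrix within $1/S$ of $\mathsf e$. For compactly supported Lipschitz $f$,*
$$\frac1{|\Omega_g|}\int f\,d(g\mu_T)=\mu_X(f)+\begin{cases}O(S^{-\kappa}\|f\|_{\rm Lip}),& r=1,\\ O_f(1/\log S),& r\ge2.\end{cases}$$

(b) *Fix a cyclic basis. There are distributions $\mathcal D_0,\dots,\mathcal D_{r-1}$ on $X$, with $\mathcal D_{r-1}=|\Pi|\,\mu_X$, such that for $R\ge2$ and smooth $f$ supported in $\{\operatorname{ht}\le K\}$,*
$$\int f\,d(a_R\mu_T)=\sum_{k=0}^{r-1}\mathcal D_k(f)(\log R)^k+O\big(K^C\|f\|_{C^l}R^{-\kappa}\big).$$

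Applying (b) to $f(b\,\cdot)$ treats all $g\in ba_RT$, at the cost of a factor $\|b\|^C$.

**Theorem B (counting).** *Let $p\in\mathcal O[z]$ be monic and squarefree of degree $N$, with $r$ irreducible factors over $M$. For every norm on $M_N(\mathbb K)$ there is a polynomial $Q$ of degree exactly $r-1$ such that*
$$\#\{A\in M_N(\mathcal O):\det(z-A)=p,\ \|A\|\le R\}=R^DQ(\log R)+O(R^{D-\kappa}).$$

In particular, the Eskin–Mozes–Shah count has a power saving in every dimension.

Both theorems rest on the following result about the centralizer of $\mathsf e$. Put $n=N-1$ and $u(y)=\exp(\sum_{k=1}^ny_k\mathsf e^k)$ for $y\in\mathbb K^n$. Let $\mathcal Q$ be the unit cube in $\mathbb K^n\cong\mathbb R^{mn}$.

**Theorem C.** *Fix a basis. For all $x\in X$, $R\ge1$ and bounded Lipschitz $f$,*
$$\int_{\mathcal Q}f(a_Ru(y)x)\,dy=\mu_X(f)+O\big(\operatorname{ht}(x)R^{-\kappa}\|f\|_{\rm Lip}\big).$$

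**Scope.** Theorem B strengthens the counting theorem of [Z1] in its full generality. Theorem A gives no rate when $\operatorname{Ad}(g)\mathfrak t$ stays away from the regular nilpotent elements. The directions it covers are generic for the volume of norm balls (Lemma 7). This notion of genericity differs from that for unipotent rays, which Sarkar shows typically have non-regular limits when $N\ge5$.

**Origins of the method.** The proof of Theorem C uses no theorem of Ratner type and no projection theorem. It is a finitary entropy argument in the spirit of Margulis–Tomanov [MT]. Slicing an eccentric box across scales is an idea of Bénard–He [BH1], and submodularity is central in [BH2, Lin]. The final use of mixing follows Venkatesh [V]. Sarkar [Sa] introduced the effective passage from tori to regular centralizers. Invariant flags are also used in [LSZ].

### Standard facts

**(F1)** Every $x\in X$ is $g\Gamma$ with $\|g\|\ll\operatorname{ht}(x)^C$. Hence the injectivity radius at $x$ is $\gg\operatorname{ht}(x)^{-C}$. The matrices over $M$ with bounded denominator and a given squarefree characteristic polynomial lie in finitely many $\Gamma$-orbits. See [BHC, Bo].

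**(F2)** For bounded Lipschitz $f$ of mean zero, $|\langle gf,f\rangle|\ll\|g\|^{-c}\|f\|_{\rm Lip}^2$. This follows by smoothing from the strong spectral gap for irreducible lattices [KM2, KS].

**(F3)** Fix an analytic map $\phi:\mathbb R^k\to G$ and a ball $\mathcal U\subset\mathbb R^k$. Let $g,h\in G$ and $0<\beta\le1$. Suppose that $\sup_{y\in\mathcal U}\|g\phi(y)h\mathbf w\|\ge\beta$ for every nonzero $\mathbf w$ in every exterior power of $\Lambda$. Then
$$|\{y\in\mathcal U:\operatorname{ht}(g\phi(y)h\Gamma)>K\}|\ll(\beta K)^{-c}.$$
See [KM1, Proposition 3.4 and Theorem 5.2].

## 2. Proof of Theorem C

We show that each application of $a_\rho$ contracts the logarithmic density of our measure, summed over many scales. Once the density is small, mixing finishes the proof.

### 2.1 Linear algebra

Let $d=\dim G$. Write $\mathfrak g=\bigoplus_{k=-n}^n\mathfrak g_k$, where $\operatorname{Ad}(a_R)$ acts on $\mathfrak g_k$ by $R^k$. Thus $\mathfrak g_n=\mathbb K\mathsf e^n$. Put
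$$\mathfrak f_k^y=\operatorname{Ad}(u(y))^{-1}\bigoplus_{i\le k}\mathfrak g_i.$$

**Lemma 1.** *For $(y_0,\dots,y_d)\in(\mathbb K^n)^{d+1}$ outside a proper real algebraic subset,*
$$\mathfrak f_k^{y_0}+\mathfrak f_{-k-1}^{y_1}=\mathfrak g\ \ (-n\le k<n),\qquad \mathfrak f_{n-1}^{y_0}+\mathfrak g_n=\mathfrak g,\qquad \mathfrak f_k^{y_0}+\sum_{i=1}^d\mathfrak f_{-n}^{y_i}=\mathfrak g\ \ (k=-1,0).$$

*Proof.* It suffices to satisfy each relation once. We may take $\mathbb K=\mathbb R$ and $y_0=0$. The second relation is then clear.

For the first, take $u(y_1)^{-1}=\exp\mathsf e$. In the principal $\mathrm{SL}_2$ containing $a_R$ and $\exp \mathsf e$, we have $\exp\mathsf e=\ell w\ell'$, with $\ell,\ell'$ lower triangular and $w$ the Weyl element. Both $\ell$ and $\ell'$ preserve every $\mathfrak f^0_k$, and $w\mathfrak f^0_{-k-1}=\bigoplus_{i>k}\mathfrak g_i$. The relation follows.

For the third, let $W=\sum_y\mathfrak f^y_{-n}$. This graded subspace is the sum of at most $d$ of its summands, so it suffices to show $W\supset\mathfrak g_k$ for $k\ge0$. The element $u=(1-s\mathsf e)(1-t\mathsf e)^{-1}$ is of the form $u(y)$, and
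$$uE_{N1}u^{-1}=\sum_{0\le i,j\le n}\alpha_i\beta_jE_{N-i,1+j}.$$
Here $\alpha_0=\beta_0=1$, while $\alpha_i=(t-s)t^{i-1}$ and $\beta_j=(s-t)s^{j-1}$ for $i,j\ge1$. The term $(i,j)$ has weight $i+j-n$.

In weight $k>0$ all terms have $i,j\ge1$. Their coefficients are linearly independent polynomials, so $W\supset\mathfrak g_k$. In weight $0$, the $n-1$ coefficients with $i,j\ge1$, together with $\alpha_0\beta_n$, are independent. Since $\dim\mathfrak g_0=n$, we get $W\supset\mathfrak g_0$. ∎

### 2.2 Densities

Fix a large even integer $J$, and let $\rho$ be large in terms of $J$. Let $B_j\subset\mathfrak g$ be the ball of radius $\rho^{-j}$. For $7N\le j\le2J$, a *box of level $j$* is a symmetric convex body between $B_{j+2N}$ and $B_{j-2N}$. For $Z,Z'$ in a bounded dilate of $B_{j-2N}$,
$$\exp Z\exp Z'=\exp\big(Z+Z'+O(\rho^{-j-2N-1})\big). \tag{1}$$
The error is negligible compared with every box of that level.

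Write $Ez=\exp(E)z$, so that $z'\in Ez$ if and only if $z\in Ez'$. For a probability measure $\nu$ on $X$, put
$$\lambda_\nu(z,E)=\log_\rho\frac{\nu(Ez)}{|E|}.$$

For random quantities, write $\alpha\lesssim\beta$ if for every $\varepsilon>0$ there is $c>0$ such that $\Pr(\alpha>\beta+\varepsilon)\le\rho^{-c}$ for large $\rho$. Write $\alpha\approx\beta$ if this holds in both directions. The constants may depend on $\varepsilon$ and $J$, but are uniform in the measures and boxes. We may add and compose boundedly many such relations. By Fubini's theorem, the boxes may depend on random parameters independent of $z$.

Let $X_\rho$ be the set of $z$ for which $Z\mapsto\exp(Z)z$ is injective on $B_1$. In Lemmas 2–4, $z$ has law $\nu$, we abbreviate $\lambda_\nu(z,E)$ to $\lambda(E)$, and we assume
$$\nu(X\setminus X_\rho)\le\rho^{-c},\qquad \|u(y)\nu-\nu\|_{TV}\ll\rho^{-1}\quad\text{for bounded }y. \tag{2}$$

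**Lemma 2.** *For boxes of a common level:*

(a) *If $E\subset F$, then $0\lesssim\lambda(F)\lesssim\lambda(E)\le\lambda(F)+\log_\rho(|F|/|E|)$. In particular, boxes comparable up to bounded dilation have $\approx$ equal densities.*

(b) *If $\|\nu'-\nu\|_{TV}\ll\rho^{-1}$, then $\lambda_{\nu'}(z,E)\approx\lambda(E)$. This does not require (2).*

(c) *$\lambda(E)+\lambda(F)\lesssim\lambda(E\cap F)+\lambda(E+F)$.*

*Proof.* Let $E\subset F$ and $z'\in X$. Cover $(3F)z'$ by $O(|F|/|E|)$ sets $\exp(Z+E/4)z'$. By (1), each of these is contained in $Ez$ for each of its points $z$. Hence
$$\int_{(3F)z'}\frac{d\nu(z)}{\nu(Ez)}\ll\frac{|F|}{|E|}. \tag{3}$$
Integrating over $z'$ against any probability measure $\nu'$ gives
$$\int\frac{\nu'(Fz)}{\nu(Ez)}\,d\nu(z)\ll\frac{|F|}{|E|}.$$
So $\lambda_{\nu'}(z,F)\lesssim\lambda(E)$ by Markov's inequality.

The choices $\nu'=\mu_X$ (with $E=F$) and $\nu'=\nu$ give the first two inequalities of (a). The third is trivial. For (b), take $E=F$ and also exchange $\nu$ and $\nu'$. The exchange alters probabilities by $O(1/\rho)$.

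For (c), put $H=E+F$. It suffices to bound
$$\int_{X_\rho}\frac{\nu(Ez)\,\nu(Fz)\,d\nu(z)}{\nu((E\cap F)z)\,\nu((4H)z)}
=\iint\int_{X_\rho\cap Ez'\cap Fz''}\frac{d\nu(z)\,d\nu(z'')\,d\nu(z')}{\nu((E\cap F)z)\,\nu((4H)z)}$$
by a constant. Suppose the inner domain contains a point $z_0$. Then $z''\in(2H)z'$. By injectivity at $z_0$, the domain lies in $(3E)z_0\cap(3F)z_0=(3(E\cap F))z_0$. Each of its points satisfies $(4H)z\supset(2H)z'$. By (3), the inner integral is $\ll1/\nu((2H)z')$. Integrating over $z''\in(2H)z'$ and then over $z'$ gives $O(1)$. ∎

For a subspace $W\subset\mathfrak g$, put
$$W[j]=B_{j+1}+(W\cap B_j),\qquad\psi_j(W)=\lambda(B_{j+1})-\lambda(W[j]),\qquad\pi_j=\lambda(B_{j+1})-\lambda(B_j).$$
By Lemma 2(a), both $\psi_j(W)$ and $\pi_j$ are $\gtrsim0$ and $\lesssim d$. Put $\theta=1/(2d+1)$.

**Lemma 3.** *If $y$ is uniform in $\mathcal Q$ and independent of $z$, then*
$$\sum_{k=-n}^{n-1}\psi_j(\mathfrak f_k^y)\gtrsim(n+\theta)\pi_j.$$

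*Proof.* First we show $\psi_j(\mathfrak g_n)\lesssim0$. Let $\nu'$ be the average of $\exp(Z)\nu$ over $Z\in\mathfrak g_n\cap B_j$. It is within $O(1/\rho)$ of $\nu$ by (2). Let $z\in X_\rho$. If $\exp(Z)z'\in B_{j+1}z$, then $z'\in(2\mathfrak g_n[j])z$, and $z'$ determines $Z$ up to $O(\rho^{-j-1})$. Thus
$$\nu'(B_{j+1}z)\ll\rho^{-m}\,\nu\big((2\mathfrak g_n[j])z\big).$$
Since $|\mathfrak g_n[j]|\asymp\rho^m|B_{j+1}|$, Lemma 2(a),(b) prove the claim.

Next take independent uniform $y_0,\dots,y_d\in\mathcal Q$, and let $\sum W_i=\mathfrak g$ be one of the relations of Lemma 1. Lemma 2(a),(c) give $\lambda(E)+\lambda(F)\lesssim\lambda(B_{j+1})+\lambda(E+F)$ whenever $E,F\supset B_{j+1}$. Therefore
$$\sum_i\psi_j(W_i)\gtrsim\lambda(B_{j+1})-\lambda\Big(\sum_iW_i[j]\Big).$$
Some maximal minor of the map $\bigoplus W_i\to\mathfrak g$ is a nonzero polynomial in the $y_i$. It exceeds $\rho^{-\varepsilon}$ in absolute value outside a set of probability $O(\rho^{-c\varepsilon})$. In that case $c\rho^{-\varepsilon}B_j\subset\sum W_i[j]\subset CB_j$. By Lemma 2(a), $\sum_i\psi_j(W_i)\gtrsim\pi_j$.

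Let $\bar\psi_k$ be the mean of $\psi_j(\mathfrak f_k^{y_i})$ over $0\le i\le d$. Averaging over permutations of the $y_i$ gives
$$\bar\psi_k+\bar\psi_{-k-1}\gtrsim\pi_j,\qquad\bar\psi_{n-1}\gtrsim\pi_j,\qquad\bar\psi_0,\ \bar\psi_{-1}\gtrsim\pi_j-d\,\bar\psi_{-n}.$$
Put $\Sigma=\sum_{k=0}^{n-1}(\bar\psi_k+\bar\psi_{-k-1}-\pi_j)$. Every term is $\gtrsim0$. The term $k=n-1$ gives $\Sigma\gtrsim\bar\psi_{-n}$, and the term $k=0$ gives $\Sigma\gtrsim\pi_j-2d\,\bar\psi_{-n}$. Hence $\Sigma\gtrsim\theta\pi_j$.

Finally, suppose the asserted inequality fails by more than $\varepsilon$ with probability $P$. By Jensen's inequality it fails for all of $y_0,\dots,y_d$ with probability at least $P^{d+1}$. On that event $\Sigma<\theta\pi_j-\varepsilon$. So $P^{d+1}\le\rho^{-c}$. ∎

Put $j_0=10N$ and $\Phi_\nu(z)=\sum_{j=j_0}^J\lambda_\nu(z,B_j)$.

**Lemma 4.** *There is $C_1$, independent of $J$, such that*
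$$\Phi_{a_\rho\nu}(a_\rho z)\lesssim(1-\theta/J)\,\Phi_\nu(z)+C_1.$$

*Proof.* Write $a=a_\rho$ and $u=u(y)$, with $y$ as in Lemma 3. Put $E=\operatorname{Ad}(au)^{-1}B_j$. Then $\lambda_{au\nu}(auz,B_j)=\lambda(E)$.

The box $E$ has side $\asymp\rho^{-j-k}$ in the direction $\operatorname{Ad}(u)^{-1}\mathfrak g_k$. So $B_{j+k+1}+(E\cap B_{j+k})$ is comparable to $\mathfrak f_k^y[j+k]$. Lemma 2(c), applied to $B_{j+k+1}$ and $E\cap B_{j+k}$, gives
$$\lambda(E\cap B_{j+k+1})-\lambda(E\cap B_{j+k})\gtrsim\psi_{j+k}(\mathfrak f_k^y).$$
Sum over $-n\le k<n$. Since $E\cap B_{j-n}$ is comparable to $E$, and $E\cap B_{j+n}$ to $B_{j+n}$, we get
$$\lambda(E)\lesssim\lambda(B_j)+\sum_{k=0}^{n-1}\pi_{j+k}-\sum_{k=-n}^{n-1}\psi_{j+k}(\mathfrak f_k^y).$$

Now sum over $j_0\le j\le J$ and replace each index $j+k$ by $j$. This changes $O(N^2)$ bounded terms. By Lemma 3,
$$\Phi_{au\nu}(auz)\lesssim\Phi_\nu(z)-\theta\big(\lambda(B_{J+1})-\lambda(B_{j_0})\big)+O(1),$$
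where $O(1)$ is independent of $J$. We have $\lambda(B_{j_0})\lesssim dj_0$ trivially, and $\Phi_\nu(z)\lesssim J\lambda(B_{J+1})$ by Lemma 2(a). Also $\Phi_\nu(z)\approx\Phi_{u\nu}(uz)$, because $u$ is bounded. Thus, with $z'=uz$,
$$\Phi_{au\nu}(az')\lesssim(1-\theta/J)\,\Phi_{u\nu}(z')+C_1.$$
Given $y$, the point $z'$ has law $u\nu$. By (2) and Lemma 2(b), we may replace $u\nu$ by $\nu$ in both subscripts and in the law of $z'$. ∎

### 2.3 Conclusion

Put $R=\rho^{J^2+1}$. We may assume that $\rho$ is large and that $\operatorname{ht}(x)\le\rho^c$ for a small $c$, since otherwise the theorem is trivial for small $\kappa$.

For $t\ge1$, let $\nu_t$ be the law of $a_\rho^tu(y)x$, with $y$ uniform in $\mathcal Q$. We check (2) for $\nu_t$. Translation by a bounded $u(y')$ shifts $y$ by $O(1/\rho)$, which gives the second condition.

For the first condition, let $\mathbf w\ne0$ lie in an exterior power of $V$. The span of the vectors $u(y)\mathbf w$ contains a nonzero vector killed by $\mathsf e$. By $\mathfrak{sl}_2$-theory, that vector has only nonnegative $a_R$-weights. So the projection of $u(y)\mathbf w$ to the nonnegative weights is not identically zero. By compactness,
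$$\sup_{y\in\mathcal Q}\|a_\rho^tu(y)\mathbf w\|\gg\|\mathbf w\|.$$
Now (F1) and (F3) give $\nu_t(\operatorname{ht}>K)\ll\operatorname{ht}(x)^CK^{-c}$, and the first condition follows.

Initially $\Phi_{\nu_1}\lesssim dJ^2$. Apply Lemma 4 a total of $J^2$ times. For $\nu=\nu_{J^2+1}$ we obtain
$$\tfrac J2\,\lambda(B_{J/2})\lesssim\Phi_\nu(z)\lesssim e^{-\theta J}dJ^2+C_1J/\theta.$$
Hence there is a constant $C_2$, **independent of $J$**, such that
$$\mathcal G=\{z\in X_\rho:\nu(B_{J/2}z)\le\rho^{C_2}|B_{J/2}|\}$$
has $\nu$-measure at least $1-\rho^{-c_J}$ for some $c_J>0$.

Put $\delta=\rho^{-J/2}$. For Lipschitz $F\ge0$, replace $F(z)$ by its mean over $(\frac13B_{J/2})z$ and use Fubini's theorem. Any set $\mathcal G\cap(\frac13B_{J/2})z'$ lies in $B_{J/2}z$ for each of its points $z$. Therefore
$$\int_{\mathcal G}F\,d\nu\ll\rho^{C_2}\mu_X(F)+\delta\|F\|_{\rm Lip}.$$

Assume $\mu_X(f)=0$ and $\|f\|_{\rm Lip}\le1$. Put $L=\delta^{-1/4}$ and $f_L(z)=L^{-1}\int_0^Lf(\exp(s\mathsf e^n)z)\,ds$. Then $\|f_L\|_{\rm Lip}\ll L^2$ and $\nu(f)=\nu(f_L)+O(L/R)$. By (F2), $\mu_X(|f_L|)\ll L^{-c_0}$, with $c_0$ independent of $J$. Taking $F=|f_L|$ gives
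$$|\nu(f)|\ll\rho^{C_2-c_0J/8}+\delta^{1/2}+\rho^{-c_J}+L/R.$$
Choosing $J>8(C_2+1)/c_0$ proves Theorem C. ∎

## 3. Torus orbits and the proof of Theorem A(a)

For linearly independent vectors $w_\tau$, the function $h(\mathcal J)=\log\|\bigwedge_{\tau\in \mathcal J}w_\tau\|$ is submodular:
$$h(\mathcal J\cap \mathcal J')+h(\mathcal J\cup \mathcal J')\le h(\mathcal J)+h(\mathcal J').$$
For any submodular $h$ and any random subset $\mathcal J$, convexity of the Lovász extension [Lo] gives
$$\mathbb E\,h(\mathcal J)\ge\int_0^1h\big(\{\tau:\Pr(\tau\in \mathcal J)>s\}\big)\,ds. \tag{4}$$

The next lemma is essentially the non-divergence estimate of [Z1]. We give a short form of its Galois averaging proof.

**Lemma 5.** *Let $\mathcal C\subset T$ be compact. If $H_I(g)\gg1$ for all $I$, then $\{t\in\mathcal C:\operatorname{ht}(gt\Gamma)>K\}$ has measure $O(K^{-c})$.*

*Proof.* By (F3) and a finite covering of $\mathcal C$, it suffices to show $\sup_Z\|g\exp(Z)\mathbf w\|\gg1$ for $0\ne\mathbf w\in\bigwedge^k\Lambda$. Here $Z$ ranges over the unit ball of $\mathfrak t$.

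Identify $M^N$ with the algebra $M[A_0]$. The primitive idempotents $w_\tau$ of $M[A_0]\otimes_{\mathbb Q}\overline{\mathbb Q}$ form a $T$-eigenbasis of $V\otimes_{\mathbb R}\mathbb C$. The Galois group of $\mathbb Q$ permutes them, and its invariant subsets correspond to the spaces $V_I$. Write $\mathbf w=\sum c_{\mathcal J}w_{\mathcal J}$ in the resulting wedge basis.

The complexified exterior power splits into $G$-invariant summands, according to the number of elements of $\mathcal J$ over each embedding of $M$. Within each summand the $w_{\mathcal J}$ have distinct $\mathfrak t$-weights. Hence
$$\sup_Z\|g\exp(Z)\mathbf w\|\gg\max_{\mathcal J}|c_{\mathcal J}|\,\|gw_{\mathcal J}\|.$$

Let $\mathcal J$ be uniform in a Galois orbit on which $c_{\mathcal J}\ne0$. These coefficients are conjugate up to sign and have bounded denominators, so $\mathbb E\log|c_{\mathcal J}|\ge-C$. The level sets in (4) are Galois invariant, so $\mathbb E\log\|gw_{\mathcal J}\|\ge\min_I\log H_I(g)-C$. The maximum is therefore $\gg1$. ∎

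Call $g$ *$S$-regular* if $\operatorname{Ad}(g)\mathfrak t$ contains a matrix within $1/S$ of $\mathsf e$. This depends only on $gT$.

**Proposition 6.** *Let $g$ be $S$-regular, with $H_I(g)\ge S$ for all proper $I$. For every convex subset $\Omega$ of the unit ball of $\mathfrak a$,*
$$\int_\Omega\int_{T^1/\Gamma_T}f(ge^\xi t\Gamma)\,dt\,d\xi=|\Omega|\,\mu_X(f)+O(S^{-c}\|f\|_{\rm Lip}).$$

*Proof.* Choose $Z_0\in\mathfrak t$ with $\|gZ_0g^{-1}-\mathsf e\|\le1/S$. Its eigenvalues are $O(S^{-1/N})$, so $\|Z_0\|\ll S^{-1/N}$. Let $L$ be a sufficiently small positive power of $S$, and put $g'=a_L^{-1}g$ and $Z=LZ_0$. Then
$$H_I(g')\gg1,\qquad g'Zg'^{-1}=\mathsf e+O(L^N/S).$$
For $y\in\mathcal Q$, put $t_y=\exp\sum_ky_k\big(Z^k-\frac1N\operatorname{tr}Z^k\big)\in T$. Then
$$t_y=1+O(S^{-c}),\qquad gt_y=\big(1+O(L^{2N}/S)\big)\,a_Lu(y)g'.$$

Translation by $t_y$ changes the domain of integration by a set of measure $O(S^{-c})$. Up to the permitted error, our integral is therefore
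$$\int_\Omega\int_{T^1/\Gamma_T}\int_{\mathcal Q}f(a_Lu(y)g'e^\xi t\Gamma)\,dy\,dt\,d\xi.$$
Apply Theorem C where $\operatorname{ht}(g'e^\xi t\Gamma)\le L^{\kappa/2}$, and Lemma 5 elsewhere. ∎

*Proof of Theorem A(a).* For $r=1$ this is Proposition 6. Let $r\ge2$, and define $L,g',Z$ as above. Put $Z'=g'Zg'^{-1}$.

If $q$ is the characteristic polynomial of $Z'$ on $g'V_{I^c}$, then $q(Z')=\mathsf e^{N-N_I}+O(S^{-c})$ has image in $g'V_I$. So $g'V_I$ is close to the span of $\mathbf e_1,\dots,\mathbf e_{N_I}$. Consequently
$$H_I(g)\gg L^{ms_I}H_I(g').$$
Choose $\xi_0$ with $H_{\{1,\dots,i\}}(g'e^{\xi_0})=1$ for all $i<r$. Submodularity gives $H_I(g'e^{\xi_0})\gg1$ for every $I$. Thus the concave function
$$h(\xi)=\min_{I\text{ proper}}\log H_I(ge^\xi)$$
satisfies $h(\xi_0)\gg\log S$.

The integrand vanishes unless $h\ge-C_f$. Dilating $\Omega_g=\{h\ge0\}$ about $\xi_0$ shows that, for $k\ge0$,
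$$|\{-C_f\le h\le k\}|\ll_f(k+1)\,|\Omega_g|/\log S.$$
Tile $\mathfrak a$ by cubes of diameter one. By Proposition 6, a cube on which $h=k+O(1)$ contributes an error $O_f(e^{-ck}+S^{-c})$. Summing gives $O_f(|\Omega_g|/\log S)$. ∎

## 4. Counting

### 4.1 Coordinates on the conjugacy class

In a cyclic basis, $A_0-\mathsf e$ is supported in the first column. The space $V_I$ is spanned by the vectors $A_0^k\prod_{i\notin I}p_i(A_0)v$ with $k<N_I$. It therefore projects isomorphically onto the first $N_I$ coordinates. Hence, for some $\mathbf w_I\ne0$,
$$a_RA_0a_R^{-1}=R\,\mathsf e+O(1),\qquad a_R\mathbf v_I=R^{ms_I}\big(\mathbf w_I+O(1/R)\big). \tag{5}$$
In particular, $a_R$ is $cR$-regular and $|\Omega_{a_R}|\sim|\Pi|(\log R)^{r-1}$.

We also have
$$s_I+s_{I'}-s_{I\cap I'}-s_{I\cup I'}=N_{I\setminus I'}N_{I'\setminus I}. \tag{6}$$
So every family $\zeta=(\zeta_I)_{I\text{ proper}}$ in a conical neighbourhood of $(s_I)$ is submodular, when extended by zero to the two improper sets. By the greedy algorithm [Lo], the support function of $\{\xi:\xi(I)\ge-\zeta_I\}$ is linear in such $\zeta$. By Minkowski's theorem, the volume of this polytope is a homogeneous polynomial $\mathcal V(\zeta)$ of degree $r-1$.

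Let $\omega$ be the quotient measure on $G/T$. Let $\mathbb P$ be the product, over the infinite places, of the projective spaces of $V$, with its rotation-invariant probability measure $d\ell$. Put
$$\varpi(v)=\prod_{\sigma:M\to\mathbb C}\|\sigma v\|^{-N}.$$
The Jacobian of $g\in G$ at $[v]\in\mathbb P$ is $\varpi(gv)/\varpi(v)$.

The cyclic vectors form one orbit of $\mathbb K[A_0]^\times$, in which $\mathbb K^\times T$ has finite index. Their lines thus form finitely many open orbits $T[v_j]$, with finite stabilizers and with union of full measure. So there are $c_j>0$ such that, for all $g\in G$ and Borel $\Theta\ge0$,
$$\int_{gT[v_j]}\Theta\,d\ell=c_j\int_T\Theta(gt[v_j])\,\varpi(gtv_j)\,dt. \tag{7}$$

Let $a_{j,R}$, $\mathsf e_j$ and $\mathbf w_{j,I}$ refer to the cyclic basis of $v_j$. By (7), $\omega\times d\ell$ is the sum of the images of $c_j\varpi(gv_j)\,dg$ under $g\mapsto(gT,g[v_j])$. Substituting $g=ba_{j,R}$ gives
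$$\int_{G/T}\Psi\,d\omega=R^D\sum_jc_j\int_G\Psi(ba_{j,R})\,\varpi(bv_j)\,db. \tag{8}$$
With $A=gA_0g^{-1}$, the element $b$ satisfies
$$bA_0^kv_j=(A/R)^k\,bv_j\qquad(0\le k\le n). \tag{9}$$

We use the unfolding identity of [DRS]. If $f(g\Gamma)=\sum_{\gamma\in\Gamma}\varphi(g\gamma)$ and $\Psi$ is a function on $G/\Gamma_T$, with $\varphi,\Psi\ge0$, then
$$\int_G\varphi(h)\sum_{\gamma\in\Gamma/\Gamma_T}\Psi(h\gamma)\,dh=\int_{G/T}\int_{T/\Gamma_T}\Psi(gt)f(gt\Gamma)\,d\mu_T(t)\,d\omega(g). \tag{10}$$

**Lemma 7.** *Let $R\ge2$ and $\mathcal B_R=\{gT:\|gA_0g^{-1}\|\le2R\}$.*

(a) *We have $\omega(\mathcal B_R)\ll R^D$. For $1\le K\le R$, the range $\|b\|>K$ in (8) contributes $O(R^DK^{-c})$ to $\omega(\mathcal B_R)$.*

(b) *For a fixed compact $\mathcal C\subset X$ and $gT\in\mathcal B_R$, we have $g\mu_T(\mathcal C)\ll(\log R)^{r-1}$.*

(c) *There are $O(R^D(\log R)^{r-1})$ matrices $\gamma A_0\gamma^{-1}$, $\gamma\in\Gamma$, of norm at most $R$.*

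*Proof.* (a) We use the Schur coordinates of [EMS, Sh]. They bound $\omega$ by a multiple of the image of $dk\,dB$ under a map of the form
$$A=k(B+O(1))k^{-1},$$
where $k$ is orthogonal or unitary at each place and $B$ is strictly upper triangular. Indeed, the entries above the diagonal blocks carry Lebesgue measure. A conjugate pair $\alpha\pm i\beta$ of eigenvalues at a real place gives a block $\left(\begin{smallmatrix}\alpha&x\\-\beta^2/x&\alpha\end{smallmatrix}\right)$ with $|x|\ge\beta$, which carries the measure $(1-\beta^2/x^2)\,dx$. This proves the first bound.

For the second, write $\ell=[kv']$, with $v'$ a unit vector at each place, and put $B'=B/R$. By (9), $b$ is a scalar multiple of a bounded matrix whose determinant has size, at each place,
$$\asymp\big|\det(B'^nv',\dots,B'v',v')+O(1/R)\big|=\Big|(v'_N)^N\prod_i(B'_{i,i+1})^i+O(1/R)\Big|.$$
If $\|b\|>K$, this monomial is $O(1/K)$ at some place. That condition defines a set of bounded $(B',v')$ of measure $O(K^{-c})$.

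(b) The projection onto $gV_I$ along $gV_{I^c}$ is a fixed polynomial in $gA_0g^{-1}$, so it has norm $O(R^C)$. Hence $H_I(g)H_{I^c}(g)\ll R^C$. If $ge^\xi t\Gamma\in\mathcal C$, then $H_I(ge^\xi)$ and $H_{I^c}(ge^\xi)$ are both $\gg1$. This confines each $\xi(I)$ to an interval of length $O(\log R)$.

(c) Apply (10) with a fixed small bump $\varphi$, and use (a) and (b). ∎

The next lemma produces the lower-order terms without computing them.

**Lemma 8.** *Fix $L$ and $Y_0$. Suppose that for every $Y\ge Y_0$ there is a polynomial $Q_Y$ of degree less than $r$ with*
$$F(R)=Q_Y(\log R)+O(Y^{-c})\qquad(Y^L\le R\le Y^{4L}).$$
*Then $F(R)=Q(\log R)+O(R^{-c/(2L)})$ for $R\ge Y_0^L$, with a single polynomial $Q$ of degree less than $r$.*

*Proof.* Put $Y_i=Y_0^{2^i}$. The difference $Q_{Y_i}-Q_{Y_{i+1}}$ is $O(Y_i^{-c})$ on $[2L\log Y_i,4L\log Y_i]$. Since its degree is bounded, the same holds on $[0,4L\log Y_i]$. So $Q_{Y_i}$ converges to a polynomial $Q$, with $Q-Q_{Y_i}=O(Y_i^{-c})$ on that interval. Now choose $i$ with $Y_i^L\le R\le Y_i^{2L}$. ∎

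### 4.2 The smooth count

For $w$ on $M_N(\mathbb K)$, put
$$\mathcal N(R,w)=\sum_{\gamma\in\Gamma/\Gamma_T}w(\gamma A_0\gamma^{-1}/R).$$

**Proposition 9.** *For smooth $w$ supported in the unit ball, there is a polynomial $Q_w$ of degree less than $r$ such that*
$$R^{-D}\mathcal N(R,w)=Q_w(\log R)+O(\|w\|_{C^l}R^{-\kappa})\qquad(R\ge2).$$

Three consequences will be used, including within the induction.

* $Q_w$ is unique and linear in $w$, with coefficients $O(\|w\|_{C^l})$.
* By rescaling, support in a ball of radius $K\ge1$ costs a factor $K^C$.
* For a product of such orbits, the same statement holds with the exponents $D$ added and the degree bounds $r-1$ added. To see this, expand the weight in a Fourier series times a product of fixed cutoffs, and increase $l$.

*Proof.* We use induction on $N$, the case $N=1$ being trivial. Assume $\|w\|_{C^l}\le1$. We verify the hypothesis of Lemma 8.

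Let $Y$ be large. Let $K$ be a sufficiently small positive power of $Y$, and $\eta^{-1}$ a sufficiently small positive power of $K$. Let $Y^L\le R\le Y^{4L}$, with $L$ a sufficiently large constant. Call a quantity *admissible* if it equals
$$R^D\big(Q_Y(\log R)+O(Y^{-c})\big)$$
for a polynomial $Q_Y$ of degree less than $r$ that is independent of $R$. Powers of $\log R\ll\log Y$ can be absorbed in the error.

For a family $\mathcal F$ of proper sets, let $\mathcal N_{\mathcal F}$ be the part of $\mathcal N(R,w)$ where $H_I(\gamma)\le Y$ for all $I\in\mathcal F$. Let $\mathcal N^\circ$ be the part where $H_I(\gamma)>Y$ for all proper $I$. By inclusion–exclusion,
$$\mathcal N(R,w)=\mathcal N^\circ-\sum_{\mathcal F\ne\emptyset}(-1)^{|\mathcal F|}\mathcal N_{\mathcal F}.$$
We show that each term on the right is admissible.

**Step 1: the interior term $\mathcal N^\circ$.** This step uses only the Lipschitz norm, so we may assume $w\ge0$. Take $\varphi\ge0$ of integral one, supported in the $\eta$-ball of $G$, with $\|f\|_{\rm Lip}\ll\eta^{-d-1}$. Apply (10) to
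$$\Psi(g)=w(gA_0g^{-1}/R)\prod_{I\text{ proper}}\mathbf 1[H_I(g)>Y'],\qquad Y'=Ye^{\pm C\eta}.$$
By Lemma 7(c), the two resulting integrals enclose $\mathcal N^\circ$, up to an error $O(\eta R^D(\log R)^{r-1})$.

Express them by (8). By Lemma 7(a),(b), the range $\|b\|>K$ contributes $O(\eta^{-d-1}K^{-c}R^D(\log R)^{r-1})$, which is negligible. For $\|b\|\le K$ and $t\in T^1$, (5) gives
$$\log H_I(ba_{j,R}e^\xi t)=m\big(\xi(I)+s_I\log R\big)+\log\|b\mathbf w_{j,I}\|+O(K^C/R). \tag{11}$$
The conditions $H_I>Y'$ therefore define a polytope of volume $\mathcal V(\zeta)+O(\eta(\log R)^{r-1})$, where
$$\zeta_I=s_I\log R-\tfrac1m\log\big(Y/\|b\mathbf w_{j,I}\|\big).$$
Here we use that $L$ is large, so that $\zeta$ lies in the conical neighbourhood of §4.1.

On this polytope, $H_I(a_{j,R}e^\xi)\ge Y^{1/2}$ for all proper $I$. Cut it into $O((\log R)^{r-1})$ convex pieces of diameter at most one. Apply Proposition 6 on each piece to $f(b\,\cdot)$, whose Lipschitz norm is $O(K^C)$. The inner integral in (10) becomes
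$$w(gA_0g^{-1}/R)\big(\mathcal V(\zeta)+O(Y^{-c})\big),\qquad g=ba_{j,R}.$$
The error integrates to $O(R^DY^{-c})$ by Lemma 7(a).

Finally, $w(gA_0g^{-1}/R)=w(b\mathsf e_jb^{-1})+O(K^C/R)$ by (5), and $\int_{\|b\|\le K}\varpi(bv_j)\,db\ll K^C$. Hence
$$R^{-D}\mathcal N^\circ=\sum_jc_j\int_{\|b\|\le K}w(b\mathsf e_jb^{-1})\,\mathcal V(\zeta)\,\varpi(bv_j)\,db+O(Y^{-c}).$$
The main term is a polynomial in $\log R$ of degree less than $r$.

**Step 2: $\mathcal F$ contains incomparable sets $I,I'$.** Apply (10) with a fixed small bump, taking for $\Psi$ the indicator of
$$gT\in\mathcal B_R,\qquad H_I(g)\le2Y,\qquad H_{I'}(g)\le2Y.$$
In the range $\|b\|\le K$, (6) and (11) give $H_{I\cap I'}H_{I\cup I'}\ll K^CY^2/R$ on the support of $\Psi$. Both heights are $\gg1$ on the support of $f$, so this range contributes nothing. Lemma 7 then gives $\mathcal N_{\mathcal F}\ll R^DK^{-c}(\log R)^{r-1}$.

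**Step 3: $\mathcal F$ is a chain.** Write it as $I_1\subset\dots\subset I_{s-1}$ with $s\ge2$, and put $I_0=\emptyset$ and $I_s=\{1,\dots,r\}$. Let $P$ be the stabilizer of the flag $(V_{I_j})$, with nilradical $\mathfrak n$. Put
$$W_j=V_{I_j\setminus I_{j-1}},\quad\Gamma_P=\Gamma\cap P,\quad\Gamma_j=\Gamma\cap \mathrm{SL}(W_j),\quad\mathcal S=\{\gamma A_0\gamma^{-1}:\gamma\in\Gamma_P\}.$$
With $w_\gamma(A)=w(\gamma A\gamma^{-1})$, we have
$$\mathcal N_{\mathcal F}=\sum_{\substack{\gamma\in\Gamma/\Gamma_P\\H_I(\gamma)\le Y\ (I\in\mathcal F)}}\ \sum_{A\in\mathcal S}w_\gamma(A/R). \tag{12}$$

*Each coset in (12) has a representative of norm $O(Y^C)$.* Write $\gamma=k\,(g_j)_j\,u$, with $k$ in a maximal compact subgroup, $g_j\in \mathrm{GL}(W_j)$ and $u\in1+\mathfrak n$. Since $1\ll H_{I_j}(\gamma)\ll Y$, we have $|\det_{\mathbb R}g_j|^{\pm1}\ll Y$. For $0\ne v\in\Lambda\cap W_j$,
$$1\ll\|\gamma(\mathbf v_{I_{j-1}}\wedge v)\|\asymp H_{I_{j-1}}(\gamma)\,\|g_jv\|,$$
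so $\|g_jv\|\gg1/Y$.

By Dirichlet's unit theorem, we can multiply $\gamma$ on the right by an element of $\Gamma$ that acts on each $W_j$ by a unit, so that for $j<s$ the determinant $\det g_j$ has comparable size at all places. The same then holds for $j=s$, since $\prod\det g_j=1$. By (F1), right multiplication by $\prod\Gamma_j$ now gives $\|g_j\|\ll Y^C$. Finally, $\Gamma\cap(1+\mathfrak n)$ is cocompact in $1+\mathfrak n$, so $u$ can be made bounded.

In particular, the outer sum in (12) has $O(Y^C)$ terms. Each $w_\gamma$ has support radius and $C^l$ norm $O(Y^C)$.

*For sufficiently divisible $q$, the set $\mathcal S$ is invariant under translation by $\mathfrak n_0=q(\mathfrak n\cap\operatorname{End}\Lambda)$.* Choose $\beta\in M[z]$ with $\beta p'\equiv1\pmod p$, and write
$$\frac{p(x)-p(z)}{x-z}\,\beta(z)=\sum_i\alpha_i(x)\beta_i(z).$$
For $A\in\mathcal S$ and $B\in\mathfrak n_0$, put $u=\sum_i\alpha_i(A+B)\beta_i(A)$. Both $A$ and $A+B$ have characteristic polynomial $p$, so $(A+B)u=uA$. Moreover,
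$$u-1=\sum_i\big(\alpha_i(A+B)-\alpha_i(A)\big)\beta_i(A)\in\mathfrak n.$$
The elements of $\mathcal S$ have bounded denominators. So a suitable $q$ makes $u-1$ divisible by any prescribed integer, uniformly in $A$ and $B$. Arithmetic subgroups of unipotent groups contain congruence subgroups. Hence $u\in\Gamma_P$ and $A+B\in\mathcal S$.

*Reduction to smaller matrices.* For block-diagonal $A'$, the set $\mathcal S\cap(A'+\mathfrak n)$ is therefore a union of a bounded number $c(A')$ of cosets of $\mathfrak n_0$. The function $c(A')$ is invariant under $\prod\Gamma_j$. By (F1), it is supported on finitely many orbits of this group.

Put $\bar w_\gamma(A')=\int_{\mathfrak n}w_\gamma(A'+B)\,dB$, with $\mathfrak n_0$ of covolume one. The sum of $w_\gamma(\cdot/R)$ over each coset is a Riemann sum, equal to
$$R^{\dim\mathfrak n}\big(\bar w_\gamma(A'/R)+O(Y^C/R)\big).$$
It vanishes unless $\|A'\|\ll Y^CR$. The exponents $D_j$ of the blocks satisfy $D=\dim\mathfrak n+\sum D_j$. Using Lemma 7(c) for the blocks, we get
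$$\sum_{A\in\mathcal S}w_\gamma(A/R)=R^{\dim\mathfrak n}\sum_{A'}c(A')\,\bar w_\gamma(A'/R)+O(Y^CR^{D-1/2}).$$
By the product form of the induction hypothesis, this is $R^D$ times a polynomial in $\log R$ of degree at most $r-s$, plus $O(Y^CR^{D-c})$. Sum over $\gamma$. Since $L$ is large, $\mathcal N_{\mathcal F}$ is admissible.

Lemma 8 now proves the proposition for large $R$, uniformly in $w$. Bounded $R$ is covered by Lemma 7(c). ∎

### 4.3 Proof of Theorem A(b)

We may choose $v_1=v$, the given cyclic vector. The centre of $G$ lies in $T$, so we may assume that $f$ is invariant under it. By (F1) and a partition of unity, write $f(g\Gamma)=\sum_\gamma\varphi(g\gamma)$. Here $\varphi$ is smooth, invariant under the centre, supported in $\|g\|\ll K^C$, and satisfies $\|\varphi\|_{C^l}\ll K^C\|f\|_{C^l}$.

For a matrix $B$ and $\ell=[v']\in\mathbb P$, consider the linear map $A_0^kv\mapsto B^kv'$ $(0\le k\le n)$. If it has a $\mathbb K^\times$-multiple in $G$, call that multiple $b=b(B,\ell)$. It is unique up to the centre. Define
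$$w(B)=\int_{\mathbb P}\varphi(b^{-1})\,\varpi(bv)^{-1}\,d\ell,$$
with integrand zero where $b$ does not exist.

The integrand is smooth. Indeed, it vanishes near the singular maps, and $\mathbb K^\times G$ is open and closed in $\mathrm{GL}_N(\mathbb K)$. On $\|B\|\ll K^C$, the determinant of the map is $\gg K^{-C}$ at each place wherever the integrand is nonzero, taking $v'$ of unit length. So $w$ has $C^l$ norm $O(K^C\|f\|_{C^l})$ on such a ball.

Let $B=\gamma A_0\gamma^{-1}/R$. If $b$ exists, then $\gamma^{-1}ba_R$ commutes with $A_0$. Thus $b$ exists exactly when $\ell=\gamma t[v]$ for some $t\in T$. In that case $b=\gamma ta_R^{-1}$, as in (9), and $\varpi(bv)=R^{-D}\varpi(\gamma tv)$. By (7),
$$w(\gamma A_0\gamma^{-1}/R)=c_1R^D\int_T\varphi(a_Rt^{-1}\gamma^{-1})\,dt.$$
By (5), this vanishes unless $\|B\|\ll K^C$. So we may cut $w$ off smoothly outside such a ball without changing these values. Summing over $\gamma$ gives the exact identity
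$$\int f\,d(a_R\mu_T)=c_1^{-1}R^{-D}\mathcal N(R,w). \tag{13}$$
Proposition 9 gives the expansion and the continuity of its coefficients in $f$. Theorem A(a) and (5) identify the leading coefficient as $|\Pi|\mu_X(f)$. ∎

### 4.4 Proof of Theorem B

By (F1), the matrices being counted form a finite, nonempty union of $\mathrm{SL}_N(\mathcal O)$-orbits. Let $\mathcal N(R)$ be the count for one orbit. Choose a smooth $w$ with
$$\mathbf 1[\|B\|\le e^{-1/Y}]\le w(B)\le\mathbf 1[\|B\|\le1],\qquad\|w\|_{C^l}\ll Y^l.$$
Then
$$\mathcal N(R,w)\le\mathcal N(R)\le\mathcal N(Re^{1/Y},w).$$

For a large constant $L$ and $Y^L\le R\le Y^{5L}$, Proposition 9 gives
$$R^{-D}\mathcal N(R,w)=Q_w(\log R)+O(1/Y).$$
By Lemma 7(c), $Q_w$ is $O((\log Y)^{r-1})$ on the corresponding interval. Since its degree is bounded, so is its derivative. Hence
$$R^{-D}\mathcal N(R)=Q_w(\log R)+O(Y^{-1/2})\qquad(Y^L\le R\le Y^{4L}).$$
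Lemma 8 gives the required expansion, with $\deg Q\le r-1$.

Finally, apply (13) and Theorem A(b) to a fixed $f$ with $\mu_X(f)>0$. This gives $\mathcal N(CR)\gg R^D(\log R)^{r-1}$ for large $R$. So $Q$ has degree exactly $r-1$ and a positive leading coefficient. ∎
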